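\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{exa}[prop]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
\numberwithin{equation}{section}

\begin{document}

\title[Weak K\"ahler-Ricci flows on klt minimal models]{Uniform convergence of weak K\"ahler-Ricci flows on klt minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized K\"ahler-Ricci flow on a compact K\"ahler klt pair with semi-ample log canonical bundle converges to the Song-Tian canonical current, as conjectured by Eyssidieux, Guedj and Zeriahi. The potentials converge uniformly on the whole variety at the rate $O(t^3e^{-t})$, whose exponential factor is optimal. We also show that Monge-Amp\`ere potentials with $L^p$ density on a polarized klt variety are H\"older continuous across the singular locus.
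\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a compact K\"ahler klt pair of dimension $n$ such that $K_X+\Delta$ is semi-ample, and let $\omega_0$ be a K\"ahler form on $X$. The normalized K\"ahler-Ricci flow
$$\frac{\partial\omega}{\partial t}=-\Ric(\omega)+[\Delta]-\omega$$
exists for all times in a weak sense \cite{GLZ20}. This article determines its limit and estimates the speed of convergence.

Let $f:X\to Y$ be the Iitaka fibration, $\kappa=\dim Y$ and $\ell=n-\kappa$. We have $K_X+\Delta\sim_\Q f^*L$ with $L$ ample. A smooth positive metric on $L$ has a curvature form $\omega_Y$ and defines an adapted measure $\mu$ on $X$, which we normalize to have mass one. Set $\chi=f^*\omega_Y$ and $\theta_t=e^{-t}\omega_0+(1-e^{-t})\chi$. In terms of potentials the flow reads
\begin{equation}\label{flow}
(\theta_t+dd^c\f_t)^n=\binom n\kappa e^{-\ell t}e^{\dot\f_t+\f_t}\mu .
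\end{equation}
Let $V$ be the integral of $\omega_0^\ell$ over a general fibre. The canonical current is $T_{can}=f^*(\omega_Y+dd^c\f_\infty)$, where $\f_\infty$ is the bounded solution of
\begin{equation}\label{can}
V(\omega_Y+dd^c\f_\infty)^\kappa=e^{\f_\infty}f_*\mu .
\end{equation}
It was introduced by Song and Tian \cite{ST12} and extended to klt pairs by Eyssidieux, Guedj and Zeriahi \cite{EGZ16}, who showed that $f_*\mu$ has $L^p$ density for some $p>1$ and that $\f_\infty$ is continuous. Our first result gives it a modulus of continuity.

\medskip
\noindent{\bf Theorem A.} {\it Let $(X,\Delta)$ be a compact K\"ahler klt pair. Let $f:X\to Y$ be a surjective holomorphic map with connected fibres onto a normal projective variety, such that $K_X+\Delta$ is the pull-back of a $\Q$-line bundle on $Y$. Let $\omega_Y$ be any Hodge form on $Y$, and let $\phi$ be a bounded $\omega_Y$-psh function whose Monge-Amp\`ere measure has $L^p$ density, $p>1$.

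Then $\phi$ is H\"older continuous on $Y$, for the distance induced by a projective embedding. In particular $\f_\infty$ is H\"older continuous.}
\medskip

Taking $X=Y$, the theorem covers singular K\"ahler-Einstein metrics of any sign on polarized klt pairs. H\"older continuity is due to Ko\l odziej \cite{Kol08} when $Y$ is smooth, and was obtained on $Y^{reg}$ in \cite{DDG}. Across singular points it was proved for smoothable K\"ahler-Einstein varieties in \cite{GKSS}, and for $\f_\infty$ when $X$ is smooth and $\Delta=0$ in \cite{LTZ}. A version for metrics satisfying an RCD condition is announced in \cite{GSS}. Theorem A makes no assumption on the curvature.

Our main result is the following.

\medskip
\noindent{\bf Theorem B.} {\it Let $(X,\Delta)$ be a compact K\"ahler klt pair with $K_X+\Delta$ semi-ample, and let $\f_0$ be a bounded $\omega_0$-psh function. There is $C>0$ such that the solution of \eqref{flow} starting at $\f_0$ satisfies
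$$\sup_X|\f_t-\f_\infty\circ f|\le C(1+t)^3e^{-t}\quad\text{for all }t\ge0 .$$
In particular the flow converges to $T_{can}$. When $\kappa=n$, the factor $(1+t)^3$ can be replaced by $1+t$.}
\medskip

This proves \cite[Conjecture B]{EGZ16}. For $0<\kappa<n$, convergence was obtained in \cite[Theorem D]{EGZ16} under three further hypotheses: $\Delta=0$, $X$ has canonical singularities, and the fibrewise Ricci-flat (semi-flat) current is smooth on a Zariski open set. The convergence proved there is locally uniform on such a set, and a two-sided rate is given when $f$ is a submersion. For $\kappa\in\{0,n\}$ see also \cite{GLZ20}. Weak convergence in the analogous elliptic problem on log smooth pairs is \cite[Theorem G]{DGG}.

When $X$ is smooth and $\Delta=0$, the flow is known to converge weakly \cite{ST12}, smoothly away from the singular fibres \cite{TWY,HLT}, and in the Gromov-Hausdorff sense \cite{LTZ}. To our knowledge the global rate of Theorem B is new in that case too.

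For $\kappa>0$ no general bound can be better than $te^{-t}$ (Example \ref{ex}). Thus the exponential factor is optimal, and so is the whole estimate when $\kappa=n$. We do not know whether $(1+t)^3$ can be lowered to $1+t$ when $0<\kappa<n$.

\smallskip

The generic smoothness of the semi-flat current is \cite[Conjecture C]{EGZ16}, which we do not prove. This current also fails to be positive in general \cite{CGP19}. Our main tool is a positive substitute for it. Write $\mu_y$ for the conditional probability measure of $\mu$ on a general fibre $X_y$.

\medskip
\noindent{\bf Theorem C.} {\it In the setting of Theorem B, assume $0<\kappa<n$. There is $C>0$ with the following property. For every $\tau\ge1$ there are a set $Y_\tau\subset Y$ with $f_*\mu(Y\setminus Y_\tau)\le e^{-\tau}$ and an $(\omega_0+C\tau^2\chi)$-psh function $\rho$ on $X$ with $|\rho|\le C\tau^3$, such that for almost every $y\in Y_\tau$,
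$$\exp(-e^{-\tau})\,\mu_y\le V^{-1}(\omega_0+dd^c\rho)^\ell_{|X_y}\le\exp(e^{-\tau})\,\mu_y .$$}

The article is organized as follows. Section \ref{sec:fib} proves an integrability estimate on degenerating fibres, which enters the proofs of {\it Theorem A} in Section \ref{sec:hold} and of {\it Theorem C} in Section \ref{sec:sf}. We prove {\it Theorem B} in Section \ref{sec:long}. There $\rho$ is used first to build a subsolution on $X$, then to average the flow into a subsolution on $Y$.

\section{Estimates on degenerating fibres}\label{sec:fib}

\subsection{Recap on pluripotential theory}

We set $dd^c=\frac i{2\pi}\partial\bar\partial$ and often omit pull-backs. The letters $C,N$ denote large constants and $c,\alpha$ small positive ones. They depend only on the fixed data and may change from line to line. We use freely the comparison principle, the compactness of normalized quasi-psh functions and Skoda's uniform integrability theorem \cite{GZ17}.

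Let $\theta\ge0$ be a closed $(1,1)$-form of positive volume on a compact K\"ahler manifold of dimension $m$. We need the following facts.

\begin{itemize}
\item[(F1)] \cite{EGZ09} Let $0\le g\in L^p$, $p>1$. If $\int g\,dV=\int\theta^m$, then $(\theta+dd^cu)^m=g\,dV$ has a bounded solution, whose oscillation is controlled by $\|g\|_{L^p}$. If $\lambda>0$ and $g\ne0$, then $(\theta+dd^cu)^m=e^{\lambda u}g\,dV$ has a unique bounded solution.
\item[(F2)] \cite[Theorem A]{DGG} Let $\nu$ be a probability measure such that $\int e^{-\alpha(u-\sup u)}d\nu\le A$ for all $\theta$-psh $u$. If $w$ is bounded, $\theta$-psh and $(\theta+dd^cw)^m\le3(\int\theta^m)\nu$, then $\osc w$ is bounded in terms of $m,\alpha,A$ only.
\item[(F3)] \cite[\S5]{GZ12} Let $\phi$ be bounded and $\theta$-psh, with $L^p$ Monge-Amp\`ere density, $p>1$. There is $\gamma>0$ such that $\sup(v-\phi)\le C_B\|(v-\phi)_+\|_{L^1}^\gamma$ for all $\theta$-psh $v\le B$.
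\item[(F4)] Let $S_{ac}$ denote the absolutely continuous part of $S$. For closed positive $(1,1)$-currents with bounded potentials, $S_1\wedge\dots\wedge S_j\ge S_{1,ac}\wedge\dots\wedge S_{j,ac}$ and $(S^m)_{ac}=(S_{ac})^m$.
\end{itemize}

The inequality in (F4) follows from local convolution and Fatou's lemma. Conversely, suppose $S^m\ge g\,dV$ in a chart. The mixed Monge-Amp\`ere inequality \cite{Din09} gives $S\wedge H^{m-1}\ge g^{1/m}dV$ for each constant K\"ahler form $H$ with $H^m=dV$. The same then holds for $S_{ac}$, and minimizing over a countable dense set of forms $H$ gives $(S_{ac})^m\ge g\,dV$.

On a log resolution $\tilde X$ of a klt pair, an adapted measure takes the form
\begin{equation}\label{mu}
\mu=\prod_i|s_i|^{2a_i}dV,\qquad a_i>-1 .
\end{equation}
Here the divisors $D_i=(s_i=0)$ have simple normal crossings, and $a_i\le0$ unless $D_i$ is exceptional. The density is in $L^p$ for some $p>1$. A small negative power of it is integrable, so that for all Borel sets $E$,
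\begin{equation}\label{volmu}
\vol(E)\le C\mu(E)^c .
\end{equation}

\subsection{Polynomial control near the discriminant}\label{sec:loj}

Let $(W,\beta)$ be a compact connected K\"ahler manifold with a simple normal crossing divisor $\sum(s_i=0)$. Let $g:W\to Z$ be a holomorphic map onto an irreducible projective variety, of relative dimension $m$. Fix a proper subvariety $Z'\supset Z^{sing}$ such that, over $Z\setminus Z'$, the map $g$ and its restrictions to all strata of the divisor are submersions. For $z\notin Z'$ set
$$\delta=\delta(z)=\min\{1/2,\dist(z,Z')\}.$$
By \L ojasiewicz's inequality, the Jacobians of all these submersions are at least $\delta^N$ along the fibre $W_z$. The implicit function theorem, applied on balls whose radius is a power of $\delta$, gives the following.

\begin{itemize}
\item[(L1)] For all $p\in W$, $\dist(p,W_z)\le\delta^{-N}\dist(g(p),z)$.
\item[(L2)] $W_z$ is covered by at most $\delta^{-N}$ sets $\iota(\frac12\mathbb D^m)$, where $\iota:\mathbb D^m\to W_z$ is a holomorphic chart with $\delta^N\beta_{eucl}\le\iota^*\beta\le\beta_{eucl}$. Up to a factor in $[\delta^N,\delta^{-N}]$, each $|s_i|\circ\iota$ equals $1$ or $|w_{j(i)}-c_i|$, with $|c_i|\le2$ and distinct indices $j(i)$.
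\end{itemize}

\subsection{Uniform integrability}

For one-parameter families, estimates related to the next lemma appear in \cite{DGG,Li20,Cao26}. The proof below works over any base and does not use semistable reduction.

\begin{lem}\label{skoda}
There are $\alpha,N>0$ such that for every $z\notin Z'$, every connected component $\Sigma$ of $W_z$ and every $\beta$-psh function $u$ on $\Sigma$,
$$\int_\Sigma e^{-\alpha(u-\sup u)}\beta^m\le\delta(z)^{-N}.$$
\end{lem}

\begin{proof}
We may assume that $m\ge1$ and, by \cite{BK07}, that $u$ is smooth. The volume of $\Sigma$ is uniformly bounded. Integrating $dd^cu\ge-\beta$ against $\min\{(u-a)_+,b-a\}\,\beta^{m-1}$ gives
\begin{equation}\label{energy}
\int_{\{a<u<b\}}du\wedge d^cu\wedge\beta^{m-1}\le C(b-a).
\end{equation}

\noindent{\bf Step 1.} We claim that there are numbers $t_1,\dots,t_J$, with $J\le C$, such that
\begin{equation}\label{conc}
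\int_\Sigma e^{\alpha\min_j|u-t_j|}\beta^m\le C,\qquad\vol(|u-t_j|\le C)\ge c,\qquad\sup u\le\max_jt_j+C .
\end{equation}

By Bishop's theorem \cite{Bis64}, the Hausdorff closure of the family of all $\Sigma$ is a compact family of analytic sets of pure dimension $m$. Let $\Sigma_0$ be one of them and choose generic coordinates at a point of $\Sigma_0$. For each coordinate projection $\pi_I$ to $\C^m$ there is a product of balls $U_I\times U'_I$, centred at this point, such that $\Sigma_0$ misses $\overline U_I\times\partial U'_I$. This condition is open in $\Sigma_0$.

By compactness, finitely many such charts suffice for all $\Sigma$. That is, each $\Sigma$ is covered by sets $\bigcap_I(\frac14U_I\times U_I')$, taken from a fixed finite list, for which the maps $\pi_I:\Sigma\cap(U_I\times U'_I)\to U_I$ are branched coverings. Their degrees are bounded because $\vol(\Sigma)$ is. On these sets $\beta^m\le C\sum_I\pi_I^*dV$, so it is enough to treat one covering $\pi$ of a ball $U$, with the measure $\pi^*dV$.

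Let $u_1\ge\dots\ge u_k$ be the values of $u$ on the fibres of $\pi$, counted with multiplicity. These functions are continuous on $U$ and locally Lipschitz off the branch locus. By \eqref{energy} they lie in $W^{1,2}(U)$, with $\int_{\{a<u_j<b\}}|\nabla u_j|^2\le C(b-a)$. Let $t_j$ be a median of $u_j$. The Poincar\'e inequality for $\min\{(u_j-t_j)_\pm,s\}$ yields $\vol(|u_j-t_j|\ge s)\le C/s$. This gives the second bound in \eqref{conc}, and $\int_U|u_j-t_j|^{1/2}\le C$.

Add to $u$ a fixed local potential of $\beta$. The sum of the $j$ largest values of the resulting function on a fibre of $\pi$ is psh on $U$. Hence $\sum_{i\le j}(u_i-t_i)$ differs by $O(1)$ from a psh function $S_j$ with $\int_U|S_j|^{1/2}\le C$. The sub-mean value inequality for $(S_j)_+$ holds, up to a constant, with exponent $1/2$. So the $S_j$ are locally uniformly bounded above and stay in a compact subset of $L^1_{loc}(U)$. Skoda's theorem gives $\int_{U/4}e^{\alpha|S_j|}\le C$. Since $u_j-t_j=S_j-S_{j-1}+O(1)$, the claim follows.

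\smallskip
\noindent{\bf Step 2.} We bound the gaps between the $t_j$. As $\Sigma$ is connected, chaining the Euclidean Poincar\'e inequality through the charts of (L2) gives
$$\iint_{\Sigma\times\Sigma}|w(p)-w(p')|\le\delta^{-N}\int_\Sigma|\nabla w|$$
for Lipschitz $w$. Take $w=\min\{(u-a)_+,1\}$. By \eqref{energy} and Cauchy-Schwarz,
$$\vol(u\le a)\vol(u\ge a+1)\le C\delta^{-N}\vol(a<u<a+1)^{1/2}.$$
Let $a$ be the midpoint of a large gap, of length $2s$, between consecutive $t_j$. By \eqref{conc} we get $c^2\le C\delta^{-N}e^{-\alpha s/2}$, so $s\le C|\log\delta|$. Therefore $\sup u-u\le\min_j|u-t_j|+C|\log\delta|$, and \eqref{conc} concludes the proof.
\end{proof}

\section{H\"older continuity of the canonical potential}\label{sec:hold}

In this section we prove Theorem A. Regularizing $\phi$ on a resolution costs a small multiple of a K\"ahler form, which does not descend to $Y$. As in the Kawamata-Shokurov basepoint-free theorem, the klt condition leaves room to absorb this loss.

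We may assume that $\dim Y\ge1$, that $Y\subset\mathbb P^M$, and that $\omega_Y$ is the Fubini-Study form $\vartheta$. Let $\mu$ be the adapted measure of a smooth metric pulled back from $Y$. Then $\Ric(\mu)\ge-C\vartheta$ on $X^{reg}\setminus\Delta$.

Fix a projective resolution $\varpi:\tilde Y\to Y$ and a K\"ahler form $\beta$ on $\tilde Y$. The fibres $F_x=\varpi^{-1}(x)$ are connected. By Kodaira's lemma there is a function $q\le0$ on $\tilde Y$, with logarithmic poles along a divisor, such that
\begin{equation}\label{kod}
C\vartheta+dd^cq\ge\beta .
\end{equation}
We choose the log resolution $\tilde X$ so that it dominates $\tilde Y$, and we fix $c_0>0$ so small that $\mu'=e^{-c_0q}\mu$ has finite mass.

\subsection{Regularization}

We use a variant of the Kiselman-Demailly transform, which was applied to H\"older estimates in \cite{DDG}. For $R\ge4$ and small $\e>0$, define on $\tilde Y$
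$$\Phi(p)=\inf_{0<r\le\e^R}\Big\{\sup_{B(p,r)}\phi+\e\log(\e^R/r)\Big\}.$$

\begin{lem}\label{reg}
\begin{enumerate}
\item $\phi\le\Phi\le\sup\phi$ and $\|\Phi-\phi\|_{L^1}\le C\e^{R/2}$.
\item If $\Phi(p)\le\phi(p)+\e\Lambda$, then $\Phi\le\Phi(p)+2\e$ on $B(p,\e^Re^{-\Lambda-2})$.
\item There is a $(\vartheta+C_1\e\beta)$-psh function $\psi$ with $|\psi-\Phi|\le C_1\e$, where $C_1$ is independent of $\e$ and $R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u$ be a bounded psh function in a chart. Then $\sup_{B(p,r)}u$ exceeds the mean of $u$ on $B(p,\sqrt r)$ by at most $C\sqrt r$. This mean is $O(\sqrt r)$-close to $u$ in $L^1_{loc}$, since $\nabla u\in L^1_{loc}$.

(2) A radius $r$ that realizes the infimum up to $\e$ satisfies $r\ge\e^Re^{-\Lambda-1}$. At a point of $B(p,r/2)$, use the radius $r/2$.

(3) Cover $\tilde Y$ by charts $O'_j\Subset O_j$ in which $\vartheta=dd^ch_j$. Apply the formula defining $\Phi$ to $\phi+h_j$, with Euclidean balls. By Kiselman's minimum principle the result is a psh function, which we write $\psi_j+h_j$. The two families of balls are comparable and $h_j$ is Lipschitz, so $|\psi_j-\Phi|\le C\e$. Choose smooth functions $-1\le\zeta_j\le0$, equal to $0$ on $O_j'$ and to $-1$ near $\partial O_j$. Then $\psi=\max_j(\psi_j+3C\e\zeta_j)$ has the required properties.
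\end{proof}

\subsection{Peak sections at singular points}

Fix an irreducible subvariety $Z\subset Y$. Let $W_i\to Z$ be resolutions of the components of $\varpi^{-1}(Z)$ that dominate $Z$. Choose $Z'\subsetneq Z$ as in \S\ref{sec:loj} for all these maps, containing also the images of the other components. For $x\in Z\setminus Z'$ and $p\in\tilde Y$ we have
\begin{equation}\label{loj}
\dist(p,F_x)\le\delta(x)^{-N}\dist(\varpi(p),x)^{1/N}.
\end{equation}
Indeed, \L ojasiewicz's inequality provides a point of $\varpi^{-1}(Z)$ at distance at most $C\dist(\varpi(p),x)^{1/N}$ from $p$. If it lies over $Z'$, then \eqref{loj} is trivial. Otherwise it lifts to some $W_i$ and (L1) applies.

In homogeneous coordinates set $G_x(z)=\log\frac{|z\wedge x|^2}{|z|^2|x|^2}-1$. This function is $\vartheta$-psh and $G_x\le-1$.

\begin{lem}\label{volume}
After enlarging $Z'$, there is $a>0$ such that for all $x\in Z\setminus Z'$ and $T\ge1$,
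$$\int e^{-aG_x}d\mu'=+\infty\qquad\text{and}\qquad\int_{\{G_x\ge-T\}}e^{-aG_x}d\mu'\le\delta(x)^{-N}T^n .$$
\end{lem}

\begin{proof}
Let $\tilde Z$ be a resolution of $Z$. Let $W\to\tilde X\times\tilde Z$ be a log resolution of the ideal generated by $f(p)\wedge x$ and of the divisor of zeros and poles of $\mu'$. Apply \S\ref{sec:loj} to $W\to Z$. For $x\notin Z'$ the map $W_x\to\tilde X$ is a modification. Up to factors in $[\delta^N,\delta^{-N}]$, we have on $W_x$
$$\mu'=\prod|s_i|^{2b_i}\beta_W^n,\qquad e^{G_x}=\prod|s_i|^{2m_i}.$$
The products run over the components that dominate $Z$. Here $b_i>-1$, and the $m_i\ge0$ are not all zero.

Put $a=\min(1+b_i)/m_i$. The first assertion follows. The exponents $b_i-a(1-1/T)m_i$ are at least $-1+c/T$, so (L2) gives $\int e^{-a(1-1/T)G_x}d\mu'\le\delta^{-N}T^n$. This implies the second assertion.
\end{proof}

\begin{prop}\label{peak}
There are $R,k_1,C$ with the following property. Let $\e$ be small and $k=\lfloor c_0/(C_1\e)\rfloor$. Let $x\in Z$ satisfy $\delta(x)\ge\e$, and put $m=\inf_{F_x}\Phi$. Then there is $\sigma\in H^0(Y,\mathcal O(k+k_1))$ such that
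$$|\sigma(x)|=1\qquad\text{and}\qquad\log|\sigma|^2\le k(\phi-m)+C\log k\ \text{ on }Y .$$
\end{prop}

\begin{proof}
{\bf Step 1.} We construct $\sigma$ with an $L^2$ bound. Write $G=G_x$ and $T=\e^{-2}$. By \eqref{loj} and Lemma \ref{reg}(2) with $\Lambda=\osc\phi/\e$, we have $\Phi\ge m-2\e$ on $\{G\le1-T\}$. Hence $k\psi\ge km-C$ on this set.

Let $\xi$ be a linear form with $|\xi|\le1=|\xi(x)|$. Let $\zeta$ be a cut-off function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\sigma_0=\zeta(G+T)\,\xi^{k+k_1},\qquad\Psi=k\psi+c_0q+aG-\log(-G).$$
Let $X^\circ\subset\tilde X$ be the complement of the $D_i$ and of the poles of $q$ and $G$. It carries a complete K\"ahler metric. Since $C_1k\e\le c_0$, \eqref{kod} shows that for a fixed large $k_1$,
$$(k+k_1)\vartheta+\Ric(\mu)+dd^c\Psi\ge G^{-2}dG\wedge d^cG\quad\text{on }X^\circ.$$
View sections of $\mathcal O(k+k_1)$ as $(n,0)$-forms with values in $\mathcal O(k+k_1)\otimes K_{X^\circ}^{-1}$, the last factor being metrized by $\mu$. We apply the $L^2$ existence theorem for semi-positive singular weights on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem82}. It gives $u$ with $\bar\partial u=\bar\partial\sigma_0$ and
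$$\int|u|^2e^{-\Psi}d\mu\le CT^2\int_{\{-T\le G\le1-T\}}e^{-\Psi}d\mu\le\e^{-N}e^{-km},$$
where the last inequality uses Lemma \ref{volume}. Since $\Psi\le k\psi$, the holomorphic section $\sigma=\sigma_0-u$ satisfies
\begin{equation}\label{l2}
\int|\sigma|^2e^{-k\psi}d\mu\le k^Ne^{-km}.
\end{equation}
As $\Delta\ge0$, the measure $\mu$ locally dominates a volume form on $X^{reg}$. So $\sigma$ extends to $X^{reg}$, then to $X$ by normality, and it descends to $Y$. Near $x$, the section $u=\xi^{k+k_1}-\sigma$ is therefore holomorphic. It vanishes at $x$ by the first assertion of Lemma \ref{volume}. Thus $|\sigma(x)|=1$.

\smallskip
\noindent{\bf Step 2.} We turn \eqref{l2} into a pointwise bound. The function
$$v=(k+k_1)^{-1}\big(\log|\sigma|^2+km-N\log k\big)$$
is $\vartheta$-psh. By \eqref{l2}, $(k+k_1)v\le k\psi+R\log k$ outside a set of $f_*\mu$-measure at most $k^{-R}$. The volume of a subset of $\tilde Y$ is at most a constant times the volume of its preimage in $\tilde X$, so \eqref{volmu} applies to this set. By Lemma \ref{reg}, $\psi\le\phi+(C_1+1)\e$ outside a set of volume $C\e^{R/2-1}$.

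Altogether $v\le\phi+C_Rk^{-1}\log k$ outside a set of volume $Ck^{-cR}$, with $c$ independent of $R$. By compactness $v$ is uniformly bounded above. Now (F3) gives
$$v\le\phi+C_Rk^{-1}\log k+Ck^{-c\gamma R}\quad\text{on }\tilde Y.$$
It remains to fix $R\ge1/(c\gamma)$.
\end{proof}

\subsection{Proof of Theorem A}

We keep the same $Z$ and first show that, for small $\e$,
\begin{equation}\label{local}
|\phi(x')-\phi(x)|\le C\e|\log\e|\quad\text{if }x\in Z,\ \delta(x)\ge\e,\ x'\in Y,\ \dist(x,x')\le\e^N .
\end{equation}

Evaluating Proposition \ref{peak} at $x$ gives $m\le\phi(x)+C\e|\log\e|$. Hence the inequality
\begin{equation}\label{good}
\Phi\le\phi(x)+C\e|\log\e|
\end{equation}
holds at some point of $F_x$. We propagate it along $F_x$, which is the union of the images of a bounded number of connected components $\Sigma$ of the fibres $(W_i)_x$.

Suppose \eqref{good} holds at a point $p$ of the image of $\Sigma$. By Lemma \ref{reg}(2) it holds, with a larger $C$, on $B(p,\e^N)$. By (L2) it then holds on a subset of $\Sigma$ of volume at least $\e^{N'}$. Lemma \ref{skoda}, applied to $\psi/(C\e)$, gives $\sup_\Sigma\psi\le\phi(x)+C\e|\log\e|$. Since $F_x$ is connected, a bounded number of such steps yields \eqref{good} on all of $F_x$.

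By Lemma \ref{reg}(2) again, $\phi\le\Phi\le\phi(x)+C\e|\log\e|$ on the $\e^N$-neighbourhood of $F_x$. Since $m\ge\phi(x)$, Proposition \ref{peak} gives $|\sigma|\le k^C$ there. On this neighbourhood $|\xi|^{k+k_1}\ge1/2$, and the holomorphic function $\sigma/\xi^{k+k_1}$ has modulus one on $F_x$. Cauchy's estimates give $|\sigma|\ge1/4$ on an $\e^{N'}$-neighbourhood of $F_x$. There, Proposition \ref{peak} yields $\phi\ge\phi(x)-C\e|\log\e|$. Together with \eqref{loj}, this proves \eqref{local}.

We now prove by induction on $\dim Z$ that $|\phi(x')-\phi(x)|\le C\dist(x,x')^\alpha$ for all $x\in Z$ and $x'\in Y$. Write $\dist(x,x')=\e^N$, which we may assume small. If $\dist(x,Z')\ge\e$, in particular if $Z'=\emptyset$, we use \eqref{local}. Otherwise $x$ and $x'$ are both $2\e$-close to a point of $Z'$, and the induction hypothesis applies to the components of $Z'$. The case $Z=Y$ is Theorem A. \qed

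\section{Almost semi-flat currents}\label{sec:sf}

We return to the setting of Theorem B, with $0<\kappa<n$. Changing the metric on $L$, or multiplying $\mu$ by a constant, changes $\f_t-\f_\infty$ by $O(e^{-t})$ and does not change the measures $\mu_y$. So we may assume that $\omega_Y=\vartheta/j_0$, where $Y\subset\mathbb P^M$ is embedded by $|j_0L|$.

We work on a log resolution $(\tilde X,\beta)$ that dominates $\tilde Y$, and we write $X_y$ for the fibres of $\tilde X\to Y$. We apply \S\ref{sec:loj} to this map, and set
$$\MA_y(u)=V^{-1}(\omega_0+dd^cu)^\ell_{|X_y},\qquad f_*\mu=Vh\,\omega_Y^\kappa .$$

\subsection{Linear stability on the fibres}

A small negative power of $\delta\circ f$ is $\mu$-integrable. Hence, for $C$ large, the set $Y_\tau=\{\delta\ge e^{-C\tau}\}$ satisfies $f_*\mu(Y\setminus Y_\tau)\le e^{-\tau}$ for all $\tau\ge1$.

\begin{lem}\label{K}
There is $K=C\tau\ge1$ such that for all $y\in Y_\tau$ and all bounded $\omega_0$-psh functions $u,u'$ on $X_y$:
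\begin{enumerate}
\item $|\log h(y)|\le K$ and $\sup u-\int u\,d\mu_y\le K$;
\item if $\MA_y(u)\le3\mu_y$, then $\osc u\le K$;
\item if $0<a\le1/4$ and both $\MA_y(u)$ and $\MA_y(u')$ lie between $e^{-a}\mu_y$ and $e^a\mu_y$, then $\osc(u-u')\le12Ka$.
\end{enumerate}
\end{lem}

\begin{proof}
Up to a factor in $[\delta^N,\delta^{-N}]$, we have $h(y)\mu_y=\prod|s_i|^{2a_i}\beta^\ell$. By (L2), $\delta^N\le h\le\delta^{-N}$, and the density of $\mu_y$ has $L^p$ norm at most $\delta^{-N}$ for a fixed $p>1$. Lemma \ref{skoda} and H\"older's inequality give $\int e^{-\alpha(u-\sup u)}d\mu_y\le e^{C\tau}$. By Jensen's inequality,
$$\int e^{-\alpha(u-\sup u)/\tau}d\mu_y\le e^C.$$
This gives (1). It also gives (2), by (F2) applied to the form $\omega_0/\tau$.

For (3) we adapt the perturbation argument of \cite{Kol03}. Let $b$ be a $\mu_y$-median of $u-u'$ and $E=\{u<u'+b\}$. Solve
$$\MA_y(w)=\big(2\cdot{\bf 1}_E+1-2\mu_y(E)\big)\mu_y,\qquad\sup(w-u')=0.$$
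By (2), $w\ge u'-2K$. Put $v=(1-3a)u'+3aw$. By (F4) and the concavity of $\log\det$, we have on $E$
$$\MA_y(v)\ge e^{-a}2^{3a}\mu_y,\qquad\text{and}\qquad e^{-a}2^{3a}>e^a.$$
The set $\{u<v+b\}$ is contained in $E$, so the comparison principle forces it to be $\mu_y$-negligible. It is therefore empty, and $u-u'\ge b-6Ka$. Exchanging $u$ and $u'$ gives $u-u'\le b+6Ka$.
\end{proof}

\subsection{Plurisubharmonic variation}

The next statement is a form of the positivity of fibrewise twisted K\"ahler-Einstein metrics \cite{Sch12,Pau12,Gue16,CGP17}, here for klt fibres and transcendental classes. We derive it from a Schwarz lemma on the total space. The $L^1$ control of the negative part of the Ricci curvature in Step 2 follows \cite{CCH}.

\begin{prop}\label{var}
There is $B>0$ with the following property. Let $\lambda>0$, $A\ge0$, and let $g$ be a bounded $(\omega_0+A\chi)$-psh function. Put $A'=A+B/\lambda$. Then there is an $(\omega_0+A'\chi)$-psh function $u$ whose restriction to almost every fibre is the bounded solution of
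\begin{equation}\label{fibre}
\MA_y(u)=e^{\lambda(u-g)}h(y)\mu_y .
\end{equation}
\end{prop}

\begin{proof}
Take $B=1+2nj_0$. For $k>A'$, let $u_k$ be the bounded solution on $\tilde X$ of
\begin{equation}\label{uk}
(\omega_0+k\chi+dd^cu_k)^n=\binom n\kappa k^\kappa e^{\lambda(u_k-g)}\mu .
\end{equation}
We show that $u_k$ is $(\omega_0+A'\chi)$-psh, and then let $k\to\infty$.

\smallskip
\noindent{\bf Step 1.} By \cite{BK07} there are smooth $(\omega_0+A\chi+\e_j\beta)$-psh functions $g_j\searrow g$, with $\e_j\searrow0$. For $\eta>0$ put $\mu_\eta=\prod(|s_i|^2+\eta)^{a_i}dV$. The Aubin-Yau theorem gives a K\"ahler form
$$\hat\omega=\omega_0+k\chi+\e_j\beta+dd^cv_{j,\eta}\quad\text{with}\quad\hat\omega^n=\binom n\kappa k^\kappa e^{\lambda(v_{j,\eta}-g_j)}\mu_\eta .$$
Let $\Theta_i$ be the curvature of $\mathcal O(D_i)$. The form $\Theta_{i,\eta}=\Theta_i+dd^c\log(|s_i|^2+\eta)$ is at least $-C\frac{\eta}{|s_i|^2+\eta}\beta$, and $\Ric(\mu_\eta)=-\chi-\sum a_i\Theta_{i,\eta}$. For $C$ large, the form
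$$Q=\sum_{a_i>0}a_i\Theta_{i,\eta}+C\sum_i\frac\eta{|s_i|^2+\eta}\,\beta$$
is therefore semi-positive, and
$$\Ric(\hat\omega)\ge-\lambda\hat\omega+(\lambda(k-A)-1)\chi-Q .$$
Traces are taken with respect to $\hat\omega$, and $\Box=\tr dd^c$. Let $b$ solve $\lambda b-\Box b=\tr Q$. The maximum principle gives $b\ge0$. We claim that
\begin{equation}\label{schwarz}
\hat\omega\ge(k-A')e^{-b}\chi .
\end{equation}

Let $\Lambda$ be the largest eigenvalue of $\chi$ with respect to $\hat\omega$. Each system of unitary homogeneous coordinates defines a holomorphic section $\xi=f^*(z_0dz_1-z_1dz_0)$ of $\Omega^1\otimes f^*\mathcal O(2)$. The form $\chi_\xi=i\xi\wedge\bar\xi/(2\pi j_0|z|^4)$ has rank at most one and satisfies $\chi_\xi\le\chi$. So $w_\xi=\tr\chi_\xi\le\Lambda$. At any given point, equality holds for a suitable choice of coordinates.

Maximize $\log w_\xi-b$ over all points and all choices of coordinates. At the maximum, $w_\xi=\Lambda$. Let $\mathbf e$ be the unit vector dual to $\xi$ there, so that $\chi(\mathbf e,\bar{\mathbf e})=\Lambda$. The Bochner inequality gives
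\begin{align*}
\lambda b-\tr Q=\Box b\ge\Box\log w_\xi&\ge\Ric(\hat\omega)(\mathbf e,\bar{\mathbf e})-2j_0\tr\chi\\
&\ge-\lambda+\lambda(k-A')\Lambda-\tr Q .
\end{align*}
Hence $(k-A')\Lambda\le1+b\le e^b$ at the maximum of $\Lambda e^{-b}$. This proves \eqref{schwarz}.

\smallskip
\noindent{\bf Step 2.} As $\eta\to0$, the functions $v_{j,\eta}$ converge uniformly to the solution $v_j$ of the equation with $\mu$ in place of $\mu_\eta$, by Ko\l odziej's stability theorem \cite{Kol03}. By the comparison principle, $v_j$ decreases to $u_k$. Moreover
$$\lambda\int b\,\hat\omega^n=n\int Q\wedge\hat\omega^{n-1}.$$
If $a_i>0$, then $D_i$ is exceptional, while $\omega_0+k\chi$ comes from $X$. Thus
$$\int\Theta_{i,\eta}\wedge\hat\omega^{n-1}=D_i\cdot\{\omega_0+k\chi+\e_j\beta\}^{n-1}=O(\e_j).$$
By the Chern-Levine-Nirenberg inequality, $\int|\log|s_i||\,\beta\wedge\hat\omega^{n-1}$ stays bounded as $\eta\to0$. So the other terms of $Q$ contribute $o(1)$ as $\eta\to0$.

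The potentials are uniformly bounded along a suitable diagonal sequence, so we can arrange that $b\to0$ almost everywhere. Passing to the limit in \eqref{schwarz} gives $\gamma_k:=\omega_0+A'\chi+dd^cu_k\ge0$.

\smallskip
\noindent{\bf Step 3.} The left-hand side of \eqref{uk} is at least $\binom n\kappa(k-A')^\kappa\chi^\kappa\wedge\gamma_k^\ell$. Define $c_k\to0$ by $e^{\lambda c_k}=(k/(k-A'))^\kappa$. Slicing gives, for almost every $y$,
$$\MA_y(u_k)\le e^{\lambda(u_k+c_k-g)}h(y)\mu_y .$$
By the comparison principle, $u_k+c_k\ge u^y$ on $X_y$, where $u^y$ denotes the solution of \eqref{fibre}.

Integrating \eqref{uk} shows that $\int e^{\lambda(u_k-g)}d\mu\to V\int\omega_Y^\kappa$. In particular $\sup u_k$ is bounded, and a subsequence converges almost everywhere to an $(\omega_0+A'\chi)$-psh function $u$. It satisfies $u\ge u^y$ on almost every fibre, and
$$\int_Y\Big(\int_{X_y}e^{\lambda(u-g)}h\,d\mu_y\Big)\omega_Y^\kappa=\int_Y\omega_Y^\kappa .$$
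With $u^y$ in place of $u$, the inner integral equals one. Hence, for almost every $y$, the quasi-psh functions $u$ and $u^y$ agree almost everywhere on $X_y$, and so everywhere on $X_y$.
\end{proof}

\subsection{Proof of Theorem C}

We run a fibrewise Ricci iteration, as in \cite{CGP17}, and stop it after about $2\tau$ steps. Put $\lambda=1/(24K)$ and fix $y\in Y_\tau$. Define functions on $X_y$ by
$$r_0=0,\qquad\MA_y(r_{j+1})=e^{\lambda(r_{j+1}-r_j)}\mu_y,\qquad\MA_y(r_\infty)=\mu_y.$$
Let $o_j=\osc(r_j-r_\infty)$, so that $o_0\le K$. The comparison principle gives
$$\inf(r_j-r_\infty)\le r_{j+1}-r_\infty\le\sup(r_j-r_\infty),$$
whence $|r_{j+1}-r_j|\le o_j$. By Lemma \ref{K}(3), $o_{j+1}\le12K\lambda o_j=o_j/2$. Therefore $|r_j|\le2K$ for all $j$, and $\lambda|r_J-r_{J-1}|\le e^{-\tau}$ for $J=\lceil2\tau\rceil$.

For $j\le J$, the functions $r_j-j\lambda^{-1}\log h(y)$ are bounded by $M_\tau=2K+JK/\lambda\le C\tau^3$. Each of them solves \eqref{fibre} with $g$ equal to the previous one.

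Now define global functions by $g_0=0$ and $g_{j+1}=\max(u,-M_\tau)$, where $u$ is given by Proposition \ref{var} applied to $g_j$. By induction, $g_j$ is bounded and $(\omega_0+jB\lambda^{-1}\chi)$-psh, and it equals $r_j-j\lambda^{-1}\log h(y)$ on $X_y$ for almost every $y\in Y_\tau$.

Take $\rho=g_J$. We have $JB/\lambda\le C\tau^2$ and $\rho\ge-M_\tau$. Since $\rho\le M_\tau$ on a set of $\mu$-measure at least $1/2$, compactness gives $\sup\rho\le M_\tau+C\tau^2$. Finally $\MA_y(\rho)=e^{\lambda(r_J-r_{J-1})}\mu_y$ for almost every $y\in Y_\tau$. \qed

\section{Long term behaviour of the flow}\label{sec:long}

\subsection{The strategy}

By \cite[Theorems A and B]{GLZ20}, equation \eqref{flow} on $\tilde X$ has a unique pluripotential solution starting at $\f_0$ that is locally bounded on $[0,\infty)\times\tilde X$ and locally uniformly semi-concave in $t>0$. It is locally uniformly Lipschitz in $t>0$, and \eqref{flow} holds for almost every $t$. A bounded subsolution that is Lipschitz in time and lies below $\f$ at some time stays below $\f$ afterwards. In the setting of \cite{EGZ16}, $\f$ is the viscosity solution used there (see the introduction of \cite{GLZ20}).

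If $\kappa=0$, solve $(\omega_0+dd^c\rho)^n=V\mu$. Then $\f_\infty+e^{-t}(\rho\pm C)$ are solutions of \eqref{flow}, and Theorem B follows by comparison. Assume from now on that $\kappa>0$.

It is enough to treat large times. We fix a large $t$ and use $s\le t$ as the time variable. Let $\tau=Rt$, where $R\ge2$ is a large constant. If $\kappa<n$, take $Y_\tau$ and $\rho$ from Section \ref{sec:sf}, and let $A=C\tau^2$ be as in Theorem C. If $\kappa=n$, take $\rho=0$, $A=0$, and let $Y_\tau$ be a Zariski open set over which $\tilde X\to Y$ is an isomorphism. Put
$$\gamma=\omega_0+A\chi+dd^c\rho\ge0,\qquad\mu'_y=\MA_y(\rho),\qquad H=\|\rho\|_\infty+(A+1)\tau .$$
Then $H\le Ct^3$, and $H\le Ct$ if $\kappa=n$. Our goal is the bound $|\f_t-\f_\infty|\le CHe^{-t}$.

Applying (F4) to $\gamma+k\chi$ for all $k$ shows that $\chi^\kappa\wedge\gamma_{ac}^\ell$ is the absolutely continuous part of $\chi^\kappa\wedge\gamma^\ell$. Hence
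\begin{equation}\label{ac}
V^{-1}(\gamma_{ac})^\ell_{|X_y}=\mu'_y\quad\text{for almost every }y\in Y_\tau .
\end{equation}

\subsection{Construction of a subsolution}

\begin{prop}\label{lower}
If $R$ is large enough, then $\f_t\ge\f_\infty-CHe^{-t}$ on $\tilde X$.
\end{prop}

\begin{proof}
Let $w_0$ be a bounded $\omega_0$-psh function whose Monge-Amp\`ere measure is a multiple of $\mu$. Then $e^{-s}w_0-\kappa s-C$ is a subsolution, so
\begin{equation}\label{crude}
\f_s\ge-C(1+s)\quad\text{for all }s\ge0.
\end{equation}

Let $E=f^{-1}(Y\setminus Y_\tau)$ and $\Lambda=\binom n\kappa e^{2nt+\sup\f_\infty}$. Since $\mu(E)\le e^{-Rt}$, for $R$ large the measure $\Lambda{\bf 1}_E\mu$ has small mass, and its density is bounded in some $L^p$, $p>1$, independently of $t$. By (F1) there is an $\omega_0$-psh function $w$ with $|w|\le C$ and $(\omega_0+dd^cw)^n\ge\Lambda{\bf 1}_E\mu$.

Put $s_0=\log(2A+2)$, which is less than $t$ for $t$ large. For $s_0\le s\le t$ set $a_s=(A+1)e^{-s}\le1/2$ and
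$$u_s=(1-a_s)\f_\infty+e^{-s}\big((1-e^{-t})\rho+e^{-t}w\big)-C'\big(H+(A+1)s\big)e^{-s}.$$
Then $\dot u_s+u_s=\f_\infty-C'a_s$, and
$$\theta_s+dd^cu_s\ge(1-a_s)T_{can}+e^{-s}(1-e^{-t})\gamma+e^{-s-t}(\omega_0+dd^cw).$$
Outside $E$, (F4), \eqref{can}, \eqref{ac} and Theorem C give
$$(\theta_s+dd^cu_s)^n\ge\binom n\kappa e^{-\ell s}(1-a_s)^\kappa(1-e^{-t})^\ell\exp(-e^{-\tau})\,e^{\f_\infty}\mu .$$
On $E$, the term involving $w$ alone contributes at least $\binom n\kappa e^{\f_\infty}\mu$. Since $e^{-\tau}\le e^{-t}\le a_s$, the function $u$ is a subsolution for a large constant $C'$.

Finally $He^{-s_0}\ge\tau/2\ge s_0$. So \eqref{crude} gives $u_{s_0}\le\f_{s_0}$, after increasing $C'$. By comparison, $u_t\le\f_t$.
\end{proof}

\subsection{Averaging the flow along the fibres}

Define
$$\bar\f_s(y)=\int_{X_y}\f_s\,d\mu'_y,\qquad\Omega_s=\theta_s+dd^c\f_s,\qquad S_s=V^{-1}f_*(\Omega_s\wedge\gamma^\ell).$$
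Push-forwards are taken to $\tilde Y$, so $S_s$ is a closed positive $(1,1)$-current on $\tilde Y$. Let $\nu=e^{\f_\infty}h\,\omega_Y^\kappa$ be the Monge-Amp\`ere measure of $\f_\infty$.

\begin{lem}\label{push}
For almost every $s$, we have almost everywhere on $Y_\tau$
$$(S_{s,ac})^\kappa\ge\exp\big(\dot{\bar\f}_s+\bar\f_s-\f_\infty-e^{-\tau}\big)\,\nu .$$
\end{lem}

\begin{proof}
Write $\Omega=\Omega_{s,ac}$ and $F=\dot\f_s+\f_s$. By (F4), $\Omega^n=\binom n\kappa e^{-\ell s}e^F\mu$, so $\Omega$ is positive definite almost everywhere. Let $\Omega_{hor}$ be its restriction to the $\Omega$-orthogonal complement of the fibre, viewed as a form on $T_yY$. Put $m_y=V^{-1}e^{\ell s}\Omega^\ell_{|X_y}$. By (F4), $m_y$ has mass at most one for almost every $y$. The equation becomes
$$\Omega_{hor}^\kappa=e^F\,\frac{d\mu_y}{dm_y}\;h\,\omega_Y^\kappa .$$
We have $\Omega_s\wedge\gamma^\ell\ge\Omega_{hor}\wedge\gamma_{ac}^\ell$, so \eqref{ac} gives $S_{s,ac}(y)\ge\int_{X_y}\Omega_{hor}\,d\mu'_y$. By the concavity of $\log\det$,
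$$\log\frac{(S_{s,ac})^\kappa}{h\,\omega_Y^\kappa}\ge\int F\,d\mu'_y+\int\log\frac{d\mu_y}{d\mu'_y}\,d\mu'_y+\int\log\frac{d\mu'_y}{dm_y}\,d\mu'_y .$$
The first term is $\dot{\bar\f}_s+\bar\f_s$. The second is at least $-e^{-\tau}$ by Theorem C. The third is non-negative by Jensen's inequality.
\end{proof}

\begin{prop}\label{upper}
We have $\f_t\le\f_\infty+CHe^{-t}$ outside a set of $\mu$-measure at most $Ce^{-\tau/2}$.
\end{prop}

\begin{proof}
{\bf Step 1.} We find a potential that dominates $S_s$. Let $\gamma_0=\omega_0+A\chi$ and
$$b=V^{-1}f_*\Big(\rho\,\omega_0\wedge\sum_{i<\ell}\gamma^i\wedge\gamma_0^{\ell-1-i}\Big),$$
a function with $|b|\le\ell\|\rho\|_\infty$. Then
$$S_s=(1-e^{-s})\omega_Y+e^{-s}\big(V^{-1}f_*\omega_0^{\ell+1}+\ell A\,\omega_Y+dd^cb\big)+dd^c\bar\f_s .$$
The current $f_*\omega_0^{\ell+1}$ is closed, positive, and smooth on a Zariski open set. By \eqref{kod} there is a fixed quasi-psh function $q_1\le0$, locally bounded on a Zariski open set, such that $V^{-1}f_*\omega_0^{\ell+1}\le C_0\omega_Y+dd^cq_1$. Set
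$$a=C_0+\ell A,\quad c_s=1+ae^{-s},\quad U_s=\bar\f_s+e^{-s}(q_1+b),\quad z_s=U_s-c_s\f_\infty .$$
Then $c_s\omega_Y+dd^cU_s\ge S_s$, so $U_s$ agrees almost everywhere with a $c_s\omega_Y$-psh function. Moreover $\dot z_s+z_s=\dot{\bar\f}_s+\bar\f_s-\f_\infty$.

\smallskip
\noindent{\bf Step 2.} Let $m(s)=e^{-\tau}+(C'H+\kappa as)e^{-s}$, where $C'$ is chosen so that $z_s\le m(s)$ for $s\le1$. We have $m'+m\ge e^{-\tau}+\kappa\log c_s$.

Put $E_s=\{z_s>m(s)\}$. Apply the comparison principle to the bounded functions $c_s\f_\infty+m(s)$ and $\max(U_s,c_s\f_\infty+m(s)-1)$. Together with (F4), it gives $\int_{E_s}(S_{s,ac})^\kappa\le c_s^\kappa\,\nu(E_s)$. By Lemma \ref{push}, for almost every $s$,
$$\int_{E_s\cap Y_\tau}\exp\big(\dot z_s+z_s-m'(s)-m(s)\big)\,d\nu\le\nu(E_s).$$
The function $I(s)=\int_{Y_\tau}(z_s-m(s))_+d\nu$ is locally Lipschitz and vanishes for $s\le1$. Since $e^x\ge1+x$, the last inequality yields
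$$I'+I\le\nu(Y\setminus Y_\tau)\le Ce^{-\tau}.$$
Hence $I(t)\le Ce^{-\tau}$.

\smallskip
\noindent{\bf Step 3.} By Chebyshev's inequality and Skoda's theorem, outside a set of $\nu$-measure $Ce^{-\tau/2}$ we have $y\in Y_\tau$, $z_t(y)\le m(t)+e^{-\tau/2}$ and $q_1(y)\ge-C\tau$. For such $y$ we get $\bar\f_t(y)\le\f_\infty(y)+CHe^{-t}$.

If $\ell=0$ we are done. Otherwise $e^t\f_t$ is $\omega_0$-psh on $X_y$ and $\mu'_y\le3\mu_y$. So Lemma \ref{K}(1) gives $\sup_{X_y}\f_t\le\bar\f_t(y)+3Ke^{-t}$.
\end{proof}

\subsection{Proof of Theorem B}

The lower bound is Proposition \ref{lower}. For the upper bound, note that $\f_t$ is $(\omega_0+\chi)$-psh. By Proposition \ref{upper} and compactness, it is bounded above independently of $t$. By \eqref{volmu}, the exceptional set in Proposition \ref{upper} has volume at most $Ce^{-cRt}$, with $c$ independent of $R$. By Theorem A, $\f_\infty$ is H\"older continuous on $\tilde X$, with some exponent $\alpha\le1$.

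The sub-mean value inequality on a coordinate ball of radius $r$ now gives, at every $p\in\tilde X$,
$$\f_t(p)\le\f_\infty(p)+CHe^{-t}+Cr^\alpha+Cr^{-2n}e^{-cRt}.$$
Take $r=e^{-t/\alpha}$, with $R$ chosen so that $cR\ge1+2n/\alpha$. We obtain $\f_t\le\f_\infty+CHe^{-t}$ on $\tilde X$, which proves the theorem. \qed

\begin{exa}\label{ex}
{\rm Let $(Y,\omega_Y)$ be a compact K\"ahler manifold of dimension $\kappa>0$ with $\Ric(\omega_Y)=-\omega_Y$. Let $(E,\omega_E)$ be a flat torus of dimension $\ell\ge0$. On $X=Y\times E$ take $\omega_0=2\omega_Y+\omega_E$, with $\mu$ proportional to $\omega_Y^\kappa\wedge\omega_E^\ell$. Then $\f_\infty$ is constant. For $\f_0=\f_\infty$, the difference $u=\f_t-\f_\infty$ depends only on $t$ and solves $u'+u=\kappa\log(1+e^{-t})$. Hence $u\sim\kappa te^{-t}$.}
\end{exa}

\end{document}
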